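\documentclass[11pt,reqno]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def \proof {\noindent {\bf Proof.}\ \ }
\def \remarks {\noindent {\bf Remarks.}\ \ }
\def \endproof {{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}
\def \R {\mathbb{R}}
\def \E {\mathbb{E}}
\def \P {\mathbb{P}}
\def \AA {\mathcal{A}}
\def \e {\varepsilon}
\def \l {\lambda}
\def \vol {{\rm vol}}
\def \conv {{\rm conv}}
\def \HS {{\rm HS}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}
\title{On the number of symmetrizations needed to round a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Klartag and Milman \cite{KM} proved that $3n$ Steiner symmetrizations bring any
convex body in $\R^n$ within a bounded distance from the Euclidean ball $D$, and
that $(2+\e)n$ are enough if the distance may depend on $\e$. The distance in
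question is
$$
d(K) = \inf \{ R/r :\ rD \subseteq K \subseteq RD \}.
$$
The previous bound \cite{BLM} was of order $n \log n$. On the other hand, a very
flat ellipsoid needs $n-1$ symmetrizations, because fewer leave one of its
two-dimensional projections unchanged. So the best coefficient of $n$ lies between
$1$ and $2$. To our knowledge it has remained undetermined.

This note shows that the coefficient is $1$. The distance we reach is polynomial in
$1/\e$. We also show that it cannot be bounded independently of $\e$, so the
coefficient $1$ is approached but not attained. Throughout, $n \ge 2$, and $C, c$
are positive absolute constants.

\begin{theorem} \label{upper}
  Let $0<\e<1$. Every convex body in $\R^n$ can be transformed by at most
  $(1+\e)n$ Steiner symmetrizations into a body $K'$ with $d(K') \le C\e^{-24}$.
\end{theorem}

\begin{theorem} \label{lower}
  Let $0<\e<c$ and $n \ge \e^{-2}$. There is a symmetric convex body in $\R^n$
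  such that every body $K'$ obtained from it by at most $(1+\e)n$ Steiner
  symmetrizations satisfies $d(K') \ge c\,(\log (1/\e))^{1/7}$.
\end{theorem}

A Minkowski symmetrization replaces $K$ by the Minkowski average of $K$ and its
reflection in a hyperplane through the origin. For this operation the coefficient
$1$ is attained.

\begin{theorem} \label{minkowski}
  Every convex body in $\R^n$ can be transformed by at most $n + C\sqrt{n}$
  Minkowski symmetrizations into a body $K'$ with $d(K') \le C$.
\end{theorem}

\remarks
{\bf 1.} Let $s(n,\l)$ be the least number of Steiner symmetrizations that suffices
to reach distance $\l$ from every convex body in $\R^n$. Theorems \ref{upper} and
\ref{lower} say the following.
\begin{quote}
  For $\l \ge C$ and $n \ge n_0(\l)$,
  $$
  1 + e^{-C\l^7} \le s(n,\l)/n \le 1 + C\l^{-1/24}.
  $$
\end{quote}
We do not determine the order in $\l$ of the excess over $1$.

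{\bf 2.} Theorem \ref{minkowski} is optimal up to the term $C\sqrt n$, as a thin
needle requires $n-1$ symmetrizations. Klartag \cite{K1} used $5n$ Minkowski
symmetrizations. His conclusion, $d(K') = 1+o(1)$, is stronger than ours.

{\bf 3.} In \cite{KM}, about $n$ symmetrizations make the body close to an
ellipsoid, by way of an almost ellipsoidal projection of a section. Another $n$
turn the ellipsoid into a ball. We keep this framework, but let one orthonormal
basis do both jobs. For this the projection of the section must have the right
volume. We arrange that by a few preliminary symmetrizations, across which the
geometry of the body is carried by coverings of cardinality $e^j$ with $j \ll n$.

\medskip

Such coverings also appear in the work of Rudelson and Vershynin
\cite{RV}. They lift a projection of corank $h$, use a small ball to confine the
error of the lifting to a bounded part of the kernel, and so cover with only
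$\exp(O(h))$ translates. We use their argument for both Theorems \ref{upper} and
\ref{lower}, in the form below.

We write $N(A,B)$ for the number of translates of $B$ needed to cover $A$, and
$P_F$ for the orthogonal projection onto $F$. For a body $L$ in a $k$-dimensional
subspace $F$, let $v(L) = (\vol L/\vol (D \cap F))^{1/k}$. Ellipsoids and symmetric
bodies are centered at the origin. For a symmetric convex body $B$, a maximal
packing gives
\begin{equation} \label{packing}
  N(A,2B) \le \vol(A+B)/\vol(B).
\end{equation}

\begin{lemma} \label{lifting}
  Let $A, B$ be symmetric convex bodies, and let $H$ be a subspace such that
  $P_{H^\perp} A \subseteq P_{H^\perp} B$. Then
  $$
  N(A,2B) \le N\big((A+B) \cap H,\ B \cap H\big).
  $$
\end{lemma}

\proof
For $x \in A$ choose $f(x) \in B$ with the same projection onto $H^\perp$. Then
$x - f(x) \in (A+B) \cap H$. Hence $A \subseteq B + (A+B) \cap H$, and it remains
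to cover the second summand.
\endproof

The way back, from coverings to sections and projections, is a standard union
bound; see \cite{LPT} for sharper statements.

\begin{lemma} \label{local}
  Let $L$ be a symmetric convex body and $E$ an ellipsoid in $\R^n$, and let
  $1 \le j < n$ be an integer.

  (i) If $N(L,tE) \le e^j$, then $L \cap F \subseteq 6\sqrt{n/j}\; tE$ for some
  subspace $F$ of codimension $j$.

  (ii) If $N(E,tL) \le e^j$, then $E \subseteq 100(n/j)\,tL + G$ for some subspace
  $G$ of dimension $j$.
\end{lemma}

\proof
We may take $E=D$. For a random $j$-dimensional subspace $G$ and a unit vector $z$,
Lemma 2.2 of \cite{DG} gives
$\P\{ |P_G z| \le \frac15 \sqrt{j/n} \} \le (e/25)^{j/2} < e^{-j}$. So for any set
$Z$ of at most $e^j$ points there is $G$ with
$$
|P_G z| \ge \tfrac15 \sqrt{j/n}\, |z| \quad \text{for all } z \in Z.
$$
Put $F = G^\perp$.

(i) Choose $Z$ with $L \subseteq Z + tD$. If $x \in L \cap F$ and $|x-z| \le t$,
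then $|P_G z| \le t$. Thus $|z| \le 5\sqrt{n/j}\,t$, and the bound on $|x|$ follows.

(ii) Choose $Z \subseteq D$ with $D \subseteq Z + 2tL$. Since
$|P_F z| \le 1 - j/(50n)$ on $Z$,
$$
P_F D \subseteq \big(1 - \tfrac{j}{50n}\big) P_F D + 2t P_F L.
$$
Comparing support functions gives $P_F D \subseteq 100(n/j)\,t P_F L$.
\endproof

Let $S_u$ denote the Steiner symmetrization with respect to $u^\perp$. It is
monotone, preserves volume, commutes with dilations and maps ellipsoids to
ellipsoids. Also $S_uK + S_uL \subseteq S_u(K+L)$, and
\begin{equation} \label{commute}
  (S_u K) \cap F = S_u(K \cap F) \ \text{ if } u \in F, \qquad
  P_F S_u K = P_F K \ \text{ if } u \perp F.
\end{equation}
If $K$ is invariant under an orthogonal map $T$ with $Tu = \pm u$, so is $S_uK$.
Symmetrizing along an orthonormal basis therefore gives a body that is
unconditional in this basis. The result does not change if the original body is
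translated.

We shall need Vritsiou's extension \cite{Vr} of Pisier's theorem \cite{P} on regular
ellipsoids, with exponent $1/3$. It states that every convex body with barycenter
at the origin has a linear image $K$ for which
\begin{equation} \label{regular}
  \max\{ N(K,tD),\ N(K^\circ,tD) \} \le \exp(Cn\,t^{-1/3}) \quad \text{for } t \ge C.
\end{equation}

\begin{lemma} \label{survive}
  Let $K$ be a convex body in $\R^n$ with barycenter at the origin, and put
  $A = K \cap (-K)$ and $B = K-K$. There is an ellipsoid $E$ such that, for every
  $1 \le j \le n$ and every finite composition $S$ of Steiner symmetrizations,
  $$
  N(SB,\, t\,SE) \le e^j \quad \text{and} \quad N(SE,\, t\,SA) \le e^j,
  \qquad \text{where } t = C(n/j)^5.
  $$
\end{lemma}

\proof
We first find $E$ with
\begin{equation} \label{static}
  N(B, C(n/j)^4 E) \le e^{j/2}, \qquad N(E, C(n/j)^4 A) \le e^{j/2}.
\end{equation}
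This is a linearly invariant statement, so we assume \eqref{regular} and take $E=D$.
Note that $A^\circ \subseteq K^\circ - K^\circ$. Multiplying covering numbers, we
get for all real $h \in (0,n]$
\begin{equation} \label{polar}
  N(B, C(n/h)^3 D) \le e^h, \qquad N(A^\circ, C(n/h)^3 D) \le e^h.
\end{equation}
This gives the first half of \eqref{static}.

For each $h \in (0,n)$ there is a subspace $H$ with $\dim H \le h$ and
$$
P_{H^\perp} D \subseteq t_h P_{H^\perp} A, \qquad t_h = C(n/h)^4.
$$
Indeed, for $h \ge 1$ apply Lemma \ref{local}(i) to $A^\circ$ with codimension
$\lfloor h \rfloor$ and pass to polars. For $h<1$, use \eqref{polar} with $h/2$. The
covering number is then $1$, so $H = \{0\}$ will do.

As in \cite{RV}, we add a small ball and set $L = t_h A + \frac{1}{64} D$. Then
$D + L \subseteq 65L$. By Lemma \ref{lifting} and \eqref{packing},
$N(D,2L) \le 131^h \le e^{5h}$. That is,
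$$
D \subseteq Z_h + 2t_h A + \tfrac{1}{32} D, \qquad |Z_h| \le e^{5h}.
$$
We remove the small ball by iteration, as in the proof of Carl's inequality
\cite{C}. Substitute for the ball on the right the same inclusion with $h/2$, then
with $h/4$, and so on. Once the parameter $h'$ drops below $1$, finish with
$D \subseteq t_{h'} A$. Since $t_{h/2} = 16\,t_h$, we obtain
$N(D, 4t_h A) \le e^{10h}$. The choice $h = j/20$ completes \eqref{static}.

Now let $X,Y$ be symmetric convex bodies with $N(X,Y) \le e^{j/2}$, and put
$s = 2n/j$. Then
$$
\vol(SX + s\,SY) \le \vol(X+sY) \le e^{j/2}(1+s)^n \vol(Y) \le e^j\, \vol(s\,SY).
$$
By \eqref{packing}, $N(SX, 2s\,SY) \le e^j$. Apply this to both parts of
\eqref{static}.
\endproof

The next two facts belong to the method of \cite{BLM, KM}; we include the proofs.

\begin{lemma} \label{flag}
  (i) Every ellipsoid becomes a ball after symmetrizations along a suitable ordered
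  orthonormal basis.

  (ii) Let $G \subseteq V$ be subspaces and $W = V \cap G^\perp$. Let $S_G$, $S_W$,
  $S_{V^\perp}$ be compositions of symmetrizations along orthonormal bases of these
  subspaces, and let $S = S_{V^\perp} S_W S_G$. Then for every symmetric convex
  body $L$,
  $$
  (SL) \cap W = S_W \big( P_W (L \cap V) \big).
  $$
\end{lemma}

\proof
(i) The number $v(E)$ lies between the shortest and the longest semiaxes of $E$. So
there is a unit vector $u$ with $v(E)u \in \partial E$. Then $v(E)u$ is a semiaxis
of $S_uE$, and $v((S_uE) \cap u^\perp) = v(E)$. Continue by induction in $u^\perp$.

(ii) Let $L_1 = S_G L$ and $L_2 = S_W L_1$. By \eqref{commute} and the reflection
symmetries of $L_1$, we have $L_1 \cap W = P_W(L_1 \cap V) = P_W(L \cap V)$.
Moreover $L_2 \cap W = S_W(L_1 \cap W)$. Both $L_2$ and $SL$ are symmetric and
invariant under the change of sign on $W$. Hence their sections by $W$ equal their
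projections onto $W$. These two projections coincide by \eqref{commute}.
\endproof

\medskip

\noindent {\bf Proof of Theorem \ref{upper}. }
If $n < 512/\e^2$, apply Lemma \ref{flag}(i) to the John ellipsoid of the body. This
gives $d(K') \le n$ after $n$ steps. So let $n \ge 512/\e^2$, and put
$$
m = \lfloor \e n/8 \rfloor, \qquad j = \lfloor m^2/(2n) \rfloor.
$$
Then $2 \le 2j \le m \le n/8$ and $n/j \le C/\e^2$. Our sequence of directions will
contain an orthonormal basis as a consecutive block, so we may translate the body
$K$ to have barycenter $0$. Take $A \subseteq K \subseteq B$, $E$ and $t$ from Lemma
\ref{survive}, and rescale so that $v(E)=1$. Every symmetrization will be applied to
all of $K$, $A$, $B$, $E$.

\smallskip
{\em Flattening the extreme axes.}
Apply Lemma \ref{flag}(i) in the span of the $m$ longest axes of $E$, and then in
the span of the $m$ shortest. Call the resulting bodies $K_1, A_1, B_1, E_1$. The
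semiaxes $\l_1 \ge \dots \ge \l_n$ of $E_1$ have product $1$. The first $m$ of them
equal $e^a$ and the last $m$ equal $e^{-b}$, for some $a,b \ge 0$. From
$\sum \log \l_i = 0$ we get $ma \le nb$ and $mb \le na$. As $m^2 \ge 2jn$, it
follows that
\begin{equation} \label{reserve}
  mb \ge 2ja \quad \text{and} \quad ma \ge 2jb.
\end{equation}

{\em Almost ellipsoidal projections of sections.}
Put $\rho = 200(n/j)t$. Lemmas \ref{survive} and \ref{local}(i) give a subspace $F$
of codimension $j$ with $B_1 \cap F \subseteq \rho E_1$. The intersection of $F$
with a translate of $tA_1$ lies in a translate of $2t(A_1 \cap F)$. Therefore
$N(E_1 \cap F, 2t(A_1 \cap F)) \le e^j$. By Lemma \ref{local}(ii), applied in $F$,
there is a $j$-dimensional subspace $G \subseteq F$ with
$E_1 \cap F \subseteq \rho(A_1 \cap F) + G$.

Let $W_0 = F \cap G^\perp$ and $E_0 = P_{W_0}(E_1 \cap F)$. For any subspace
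$W \subseteq W_0$ and $V = G \oplus W$, we have $P_W(E_1 \cap V) = E_0 \cap W$.
Consequently
\begin{equation} \label{sandwich}
  \rho^{-1} (E_0 \cap W) \subseteq P_W(A_1 \cap V) \subseteq P_W(B_1 \cap V)
  \subseteq \rho\, (E_0 \cap W).
\end{equation}

{\em Adjusting the volume.}
By Cauchy interlacing, the semiaxes $\mu_1 \ge \dots \ge \mu_{n-2j}$ of $E_0$ satisfy
$\l_{i+2j} \le \mu_i \le \l_i$. Using \eqref{reserve}, we find
$$
\sum_{i=1}^{n-2j-m} \log \mu_i \ge \sum_{i=2j+1}^{n-m} \log \l_i = mb - 2ja \ge 0,
$$
$$
\sum_{i=m+1}^{n-2j} \log \mu_i \le \sum_{i=m+1}^{n-2j} \log \l_i = 2jb - ma \le 0.
$$
So among the subspaces $W$ of codimension $m$ in $W_0$, one has
$v(E_0 \cap W) \ge 1$ and one has $v(E_0 \cap W) \le 1$. The Grassmannian is
connected, so we can fix such a subspace $W$ with $v(E_0 \cap W) = 1$.

\smallskip
{\em The main $n$ symmetrizations.}
By Lemma \ref{flag}(i), choose an orthonormal basis of $W$ for which
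$S_W(E_0 \cap W) = D \cap W$. Take any orthonormal bases of $G$ and $V^\perp$, and
apply $S_{V^\perp} S_W S_G$. We obtain bodies $K_2, A_2, B_2, E_2$, unconditional in
the same basis. Lemma \ref{flag}(ii) and \eqref{sandwich} yield
$E_2 \cap W = D \cap W$ and
\begin{equation} \label{main part}
  \rho^{-1}(D \cap W) \subseteq K_2 \cap W \subseteq \rho\,(D \cap W).
\end{equation}

{\em The remaining coordinates.}
The subspace $Y = W^\perp$ has dimension $m+2j \le 2m$. Since $v(E_2)=1$ and
$E_2 \cap W = D \cap W$, we have $v(E_2 \cap Y) = 1$. By Lemma \ref{survive},
$N(K_2,tE_2)$ and $N(E_2,tK_2)$ are at most $e^j$. Project these coverings onto $Y$.
For $K_2$ and $E_2$ the projection equals the section, and $\dim Y \ge j$, so
$$
(et)^{-1} \le v(K_2 \cap Y) \le et.
$$
By the theorem of \cite{KM}, at most $3\dim Y \le 6m$ symmetrizations with
directions in $Y$ put $K_2 \cap Y$ between the balls of $Y$ of radii
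$c\,v(K_2 \cap Y)$ and $C\,v(K_2 \cap Y)$. Apply them to $K_2$, and call the result
$K'$.

This body is still symmetric and invariant under the change of sign on $Y$. Hence
$$
\conv\big( (K' \cap W) \cup (K' \cap Y) \big) \subseteq K'
\subseteq (K' \cap W) + (K' \cap Y),
$$
and $K' \cap W = P_W K' = P_W K_2 = K_2 \cap W$. With \eqref{main part} and
$t \le \rho$, this gives $d(K') \le C\rho^2 \le C(n/j)^{12} \le C\e^{-24}$. We have
used at most $2m + n + 6m \le (1+\e)n$ symmetrizations.
\endproof

For Theorem \ref{lower} we need a body all of whose projections of a given small
dimension have large volume. A random polytope of the kind introduced by Gluskin
\cite{G} has this property. Below, $g$ is a standard Gaussian vector. Gaussian
concentration and Sudakov's minoration can be found in \cite{AGM}.

\begin{lemma} \label{polytope}
  Let $M \ge 2$ and $e^{CM^2} \le k \le e^{-CM^2} n$. There is a symmetric convex
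  body $K \supseteq D$ in $\R^n$ such that $v(K) \le C\sqrt{\log M}$, and
  $v(P_F K) \ge M$ for every $k$-dimensional subspace $F$.
\end{lemma}

\proof
Put $J = \lceil e^{C_1M^2} \rceil$ and $\Lambda = C_2M^2$. The constants $C_1$,
$C_2$, $C$ are chosen large, in this order. To an array
$u = (u_{s,i})_{s \le k,\, i \le J}$ of points in the unit ball of $\R^k$ associate
the function
$$
\psi_u(y) = \frac1k \sum_{s \le k} \max_{i \le J} \ip{u_{s,i}}{y}, \qquad y \in \R^k.
$$
Call $u$ {\em admissible} if $\psi_u$ is $(\Lambda/\sqrt k)$-Lipschitz and
$\E\,\psi_u(g) \ge 10$.

\smallskip
{\em If $Q \supseteq D$ is a symmetric convex body in $\R^k$ with $v(Q)<M$, then
$Q^\circ$ contains an admissible array.}
Polar integration and Jensen's inequality give
$\E \|g\|_Q \ge \E|g|/v(Q) \ge \sqrt k/(2M)$. Let $z = 4Mg/\sqrt k$, and let
$\xi = \xi(g)$ be the point of $Q^\circ$ nearest to $z$. The map $\xi$ is odd and
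$(4M/\sqrt k)$-Lipschitz, and $|\xi| \le 1$. The point $\xi$ maximizes
$\ip{x}{z} - |x|^2/2$ over $Q^\circ \subseteq D$, so
$\ip{\xi}{z} \ge \|z\|_Q - \frac12$. Thus $\E\ip{\xi}{z} \ge \frac32$, and
$\E|\xi|^2 \ge 1/(8M^2)$ by the Cauchy--Schwarz inequality.

Let the $u_{s,i}$ be independent copies of $\xi$. The distance between two of them
has second moment at least $1/(4M^2)$, and it is a $(6M/\sqrt k)$-Lipschitz function
of a Gaussian vector. By concentration it is smaller than $1/(5M)$ with probability
at most $\exp(-ck/M^4)$. Since $k \ge e^{CM^2}$, with probability greater than $1/2$
each of the $k$ rows of $u$ is $1/(5M)$-separated. Sudakov's minoration then gives
$\E\,\psi_u(g) \ge cM^{-1}\sqrt{\log J} \ge 10$.

The Lipschitz constant of $\psi_u$ is the maximum of $\frac1k |\sum_s u_{s,i(s)}|$
over the $J^k$ selections $i(\cdot)$. For a fixed selection, $|\sum_s u_{s,i(s)}|$
has mean at most $\sqrt k$ and is a $4M$-Lipschitz function of a Gaussian vector. It
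exceeds $\sqrt k + 8M\sqrt{k \log J}$ with probability at most $J^{-2k}$. So $\psi_u$
is $(\Lambda/\sqrt k)$-Lipschitz with probability at least $1 - J^{-k} > 1/2$. This
proves the claim.

\smallskip
Now let $\Gamma$ be an $n \times N$ standard Gaussian matrix with columns $g_l$,
where $N = \lceil \Lambda^3 n \rceil$. With probability at least $3/4$ we have
$\|\Gamma\| \le 3\sqrt N$ and $|g_l| \le 2\sqrt n$ for all $l$. For an isometric
embedding $U : \R^k \to \R^n$ and an admissible array $u$, put
$$
\Psi(U,u) = \frac1N \sum_{l \le N} \psi_u(U^* g_l).
$$
As a function of $\Gamma$, this has mean at least $10$ and Lipschitz constant at
most $\Lambda/\sqrt{kN}$. Hence
$$
\P\{ \Psi(U,u) \le 5 \} \le \exp(-12\,kN/\Lambda^2) \le \exp(-12\,\Lambda nk).
$$
When $\|\Gamma\| \le 3\sqrt N$, the Cauchy--Schwarz inequality gives
\begin{align*}
|\Psi(U,u) - \Psi(U',u)|
  &\le \frac{\Lambda}{\sqrt{kN}}\, \|(U-U')^*\Gamma\|_\HS \le 3\Lambda \|U-U'\|, \\
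|\Psi(U,u) - \Psi(U,u')| &\le 3J \max_{s,i} |u_{s,i} - u'_{s,i}|.
\end{align*}
Take a $1/(3\Lambda)$-net in the set of embeddings and a $1/(3J)$-net in the set of
admissible arrays, for these two metrics. Their sizes can be kept below
$(1+6\Lambda)^{nk}$ and $(1+6J)^{k^2J} \le e^{nk}$. By the union bound there is a
matrix $\Gamma$ with $|g_l| \le 2\sqrt n$ for all $l$, and with $\Psi(U,u) \ge 3$
for all $U$ and all admissible $u$.

Let $K$ be the convex hull of the points $\pm g_l$ and $\pm\sqrt n\, e_i$, where
$(e_i)$ is the standard basis. Then $K \supseteq D$. By \cite{CP}, the absolute
convex hull $L$ of $N' \ge n$ points of $D$ satisfies
$v(L) \le C\sqrt{\log(2N'/n)/n}$. Thus $v(K) \le C\sqrt{\log M}$. Finally, suppose
that $Q = U^*K$ has $v(Q)<M$ for some $U$. An admissible array $u$ in $Q^\circ$ has
$\psi_u \le 1$ on $Q$. Then $\Psi(U,u) \le 1$, a contradiction.
\endproof

\medskip

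\noindent {\bf Proof of Theorem \ref{lower}. }
Take $K$ from Lemma \ref{polytope} with $k = \lceil \e n \rceil$ and
$M = c\sqrt{\log(1/\e)}$. Suppose that at most $(1+\e)n$ symmetrizations turn $K$
into a body with $rD \subseteq K' \subseteq RD$. Then $r \le v(K) \le C\sqrt{\log M}$.
All intermediate bodies are symmetric and contain $D$, so $R \ge 1$.

Let $K_1$ be the body after the first $n-k$ symmetrizations, or $K_1 = K'$ if there
are fewer. Some $k$-dimensional subspace $F$ is orthogonal to all directions used so
far, and $P_F K_1 = P_F K$. The remaining directions span a subspace $H$ of
dimension $h \le 2k$. By \eqref{commute},
$$
P_{H^\perp} K_1 = P_{H^\perp} K' \subseteq R\,P_{H^\perp} D, \qquad
\vol(K_1 \cap H) = \vol(K' \cap H) \le R^h\, \vol(D \cap H).
$$
Since $D \subseteq K_1$, Lemma \ref{lifting} and \eqref{packing} give
$$
N(K_1, 2RD) \le N\big( (1+R)(K_1 \cap H),\ R(D \cap H) \big)
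\le \Big( \frac{1+3R/2}{R/2} \Big)^h R^h \le (5R)^{2k}.
$$
Projecting this covering onto $F$, we get $M \le v(P_F K) \le (5R)^2 \cdot 2R$.
Therefore
$$
R/r \ge cM^{1/3}/\sqrt{\log M} \ge c\,(\log(1/\e))^{1/7},
$$
as required.
\endproof

Theorem \ref{minkowski} also treats a subspace of small dimension separately, and
leaves the rest to one orthonormal basis. This basis is random, as in \cite{K1}. The
point of the next lemma is that its error term has only the factor $\sqrt{\log n}$.

\begin{lemma} \label{basis}
  Let $n \ge C$. Let $\|\cdot\|$ be a seminorm on $\R^n$ with $\|x\| \le b|x|$, and
  let $M$ be its mean on the unit sphere. For $U \in O(n)$ with columns $u_i$, put
  $\Phi_U(\theta) = {\rm Ave}_\pm \|\sum_i \pm\, \theta_i u_i\|$. If $U$ is Haar
  distributed, then with probability at least $1-1/n$,
  $$
  M/2 - Cb\sqrt{(\log n)/n} \le \Phi_U(\theta) \le 2M + Cb\sqrt{(\log n)/n}
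  \quad \text{for all } \theta \in S^{n-1}.
  $$
\end{lemma}

\proof
The unit vectors with $\theta_1 \ge \dots \ge \theta_n \ge 0$ have a $1/5$-net
$\Theta$ consisting of at most $n^C$ such vectors. To see this, cut $\{1,\dots,n\}$
into $O(\log n)$ intervals with left endpoints $a_1 = 1$,
$a_{r+1} = a_r + \lceil a_r/1000 \rceil$. Replace $\theta$ on each interval by its
first entry there. With $\theta_i = 0$ for $i>n$, the squared error is at most
$\sum_r \frac{a_r}{1000}(\theta_{a_r}^2 - \theta_{a_{r+1}}^2) \le \frac{1}{1000}$.
Now use the volumetric bound in dimension $O(\log n)$.

Signed permutations of $\Theta$ form a $1/5$-net of the sphere, and $\Phi_U$ is an
unconditional seminorm. Let $U_\pi$ be the matrix with columns $u_{\pi(i)}$. It
suffices to prove, for fixed $\theta \in \Theta$ and any constant $\kappa \ge 1$,
that with probability at least $1-n^{-\kappa}$
\begin{equation} \label{all perms}
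  |\Phi_{U_\pi}(\theta) - M| \le C_\kappa\, b\sqrt{(\log n)/n}
  \quad \text{for all permutations } \pi.
\end{equation}

We have $\E\,\Phi_U(\theta) = M$. If $V \in O(n)$ has columns $v_i$, then
\begin{equation} \label{weighted}
  |\Phi_U(\theta) - \Phi_V(\theta)| \le b \Big( \sum_i \theta_i^2 |u_i-v_i|^2 \Big)^{1/2}.
\end{equation}
We use concentration on $SO(m)$ in the Hilbert--Schmidt metric \cite{AGM}: for a set
of measure at least $\alpha$, the neighborhood of radius
$C\sqrt{m^{-1}\log(2/(\alpha\beta))}$ has measure at least $1-\beta$. All sets below
are invariant under sign changes of columns, so this applies to them on $O(m)$ as
well. By concentration and \eqref{weighted}, the set
$\AA = \{ V : |\Phi_V(\theta) - M| \le Cb/\sqrt n \}$ has measure at least $1/2$.

We move $U_\pi$ into $\AA$, one block of columns at a time. Let $s_0=0$, let
$s_1, \dots, s_{q-1}$ be the numbers $1,2,4,\dots$ not exceeding $n/2$, and let
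$s_q = n$. Let $p_r(V)$ be the conditional probability of $\AA$ given the first
$s_r$ columns of $V$. We construct $Q_r \in O(n)$, depending only on the first $s_r$
columns of $U_\pi$, such that $p_r(Q_rU_\pi) \ge 2^{-r-1}$. Start with $Q_0 = I$.

Suppose that $Q_r$ is constructed, and condition on the first $s_r$ columns of
$U_\pi$. The other columns of $Q_rU_\pi$ form a Haar distributed orthonormal basis
of a subspace of dimension at least $n/2$. The event $\{p_{r+1} \ge 2^{-r-2}\}$ has
conditional probability at least $2^{-r-2} \ge 1/(8n)$. So, except with probability
$n^{-(\kappa+2)s_{r+1}}$, the matrix $Q_rU_\pi$ is moved into this event by a
rotation $Q$ that fixes its first $s_r$ columns and satisfies
$$
\|Q-I\|_\HS \le C_\kappa \sqrt{s_{r+1} (\log n)/n}.
$$
The event involves only the first $s_{r+1}$ columns, so $Q$ can be chosen as a
measurable function of these. Put $Q_{r+1} = QQ_r$.

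At this stage there are at most $n^{s_{r+1}}$ choices of
$\pi(1), \dots, \pi(s_{r+1})$. Hence the construction succeeds for all $\pi$ with
probability at least $1-n^{-\kappa}$. The matrix $V = Q_qU_\pi$ belongs to $\AA$,
and its first $s_r$ columns are those of $Q_rU_\pi$. Summing a geometric series, we
get $\|Q_r-I\|_\HS^2 \le C_\kappa s_r (\log n)/n$. Therefore
$$
\sum_{i \le s} |u_{\pi(i)} - v_i|^2 \le C_\kappa\, s\, (\log n)/n
\quad \text{for all } s \le n.
$$
As $\theta_i^2$ is non-increasing, summation by parts and \eqref{weighted} give
\eqref{all perms}.
\endproof

\medskip

\noindent {\bf Proof of Theorem \ref{minkowski}. }
By Theorem 1.3 of \cite{K2}, $Cm$ Minkowski symmetrizations bring any convex body in
$\R^m$, $m \ge 2$, to distance at most $2$. So we may assume that $n$ is large. Let
$h_K$ be the support function of $K$. Symmetrizations along an orthonormal basis
$(u_i)$ produce the support function
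$\sum \theta_i u_i \mapsto {\rm Ave}_\pm\, h_K(\sum \pm\, \theta_i u_i)$. We shall end
with such a basis, so the outcome depends only on the even part of $h_K$. Thus we
may assume that $K$ is symmetric.

Let $m = \lceil \sqrt n\, \rceil$. Choose $x_1, \dots, x_m \in K$ successively, each
as far as possible from the span of the previous ones. Let $H$ be their span and
$\beta$ the last of these distances. Then $P_{H^\perp}K \subseteq \beta D$, and the
points $x_i$ are $\beta$-separated. Put $w = \E\,h_K(g)$ and
$w_H = \E\,h_K(P_Hg) \le w$. By Sudakov's minoration, $\beta \le Cw_H/\sqrt{\log n}$.

Apply $Cm$ symmetrizations with directions in $H$ that bring $P_HK$ to distance at
most $2$, followed by $m$ more along an orthonormal basis of $H$. They preserve $w$,
$w_H$ and $P_{H^\perp}K$. The resulting body $K_1$ satisfies $K_1 \cap H = P_HK_1$.
Hence
$$
\frac{c\,w_H}{\sqrt m}\, |P_Hx| \le h_{K_1}(x)
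\le \Big( \frac{Cw_H}{\sqrt m} + \beta \Big) |x| \le \frac{Cw_H}{\sqrt{\log n}}\, |x|.
$$
Choose a basis for which Lemma \ref{basis} holds for both seminorms $h_{K_1}(x)$ and
$|P_Hx|$. Their means on the sphere are of order $w/\sqrt n$ and $\sqrt{m/n}$
respectively, and $m$ is much larger than $\log n$. Symmetrizing $K_1$ along this
basis gives a body $K'$ with
$$
\max\{ cw - Cw_H,\ c\,w_H \} \le \sqrt n\, h_{K'}(x) \le Cw
\quad \text{for all } x \in S^{n-1}.
$$
The left side is at least a constant multiple of $w$, so $d(K') \le C$.
\endproof

\end{document}
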